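\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\widetilde O}
\newcommand{\hO}{\widehat O}
\newcommand{\MM}{\operatorname{MM}}
\newcommand{\F}{\mathbb F}
\newcommand{\mA}{\mathbf A}\newcommand{\mB}{\mathbf B}
\newcommand{\mE}{\mathbf E}\newcommand{\mI}{\mathbf I}
\newcommand{\mM}{\mathbf M}\newcommand{\mP}{\mathbf P}
\newcommand{\mQ}{\mathbf Q}\newcommand{\mZ}{\mathbf Z}

\title{Fully Dynamic Shortest Paths in $O(n^{1.572})$ Time\\ Against an Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully dynamic algorithm for unweighted directed graphs that returns an exact shortest path between any two query vertices in $O(n^{1.572})$ worst-case update and query time. It is randomized and works against an adaptive adversary.

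The best previous algorithm, by Alokhina and van den Brand (SODA'24), takes $O(n^{1.823})$ time per update and $O(n^{1.747})$ time per query. No progress on matrix multiplication can bring its update bound below $n^{1.75}$. With other parameters, our algorithm has $O(n^{1.715})$ query time and $O(n^{1.536})$ update time, the same update time as the fastest known algorithm that returns only the distance.

The main idea is to route the path through a random sample that the adversary is allowed to learn. We show that $F$ updates can make this sample fail on only $O(F)$ pieces of a shortest path. A second sample, which has no influence on the output, repairs those pieces.
\end{abstract}

\section{Introduction}

A fully dynamic shortest path algorithm stores a graph under edge insertions and deletions and answers path queries. On dense graphs the baseline is breadth-first search, with $O(n^2)$ time per query. A polynomial improvement for both updates and queries is believed to require fast matrix multiplication \cite{AW14}.

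For the \emph{length} of a shortest path, Sankowski \cite{San05} gave the first subquadratic algorithm, and a sequence of improvements followed \cite{BNS19,BFN22,KS23}. Recently van den Brand, Karczmarz and Patel \cite{BKP26} reached $O(n^{1.58})$ by maintaining a Frobenius form of the adjacency matrix. Their bound becomes $O(n^{1.536})$ with the new results on matrix multiplication \cite{Ope26,Uzn26,ABZ26}.

Reporting the \emph{path} has remained much slower. One obstacle is that a distance is unique, while a path usually is not. A returned path can therefore expose the random choices of the algorithm, and an adaptive adversary can use them to select later updates. Bergamaschi et al.\ \cite{BHG21} reported paths in $O(n^{1.897})$ time against oblivious adversaries. Alokhina and van den Brand \cite{AB24} handled adaptive adversaries with $O(n^{1.823})$ update time, by drawing a new hitting set after every update. To our knowledge this is still the best bound, even against oblivious adversaries.

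We remove most of the difference between the two problems.

\subsection{Our Results and Comparison to Previous Work}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|c|}
\hline
Reference & Update & Query & Update, using Fact~\ref{fact:mm} & Path\\
\hline\hline
\cite{KS23} & 1.673 & 1.673 & 1.625 & no\\
\cite{BKP26} & 1.58 & 1.58 & 1.536 & no\\
\hline
\cite{BHG21} & 1.897 & 1.897 & & oblivious\\
\cite{AB24} & 1.823 & 1.747 & $\ge 1.75$ & adaptive\\
\hline
Theorem~\ref{thm:main}(a) & 1.572 & 1.572 & 1.572 & adaptive\\
Theorem~\ref{thm:main}(b) & 1.536 & 1.715 & 1.536 & adaptive\\
\hline
\end{tabular}
\caption{Exponents of $n$ for exact pair queries in unweighted digraphs. The first two numeric columns give the bounds as stated in each paper.}
\label{tbl}
\end{table}

\begin{theorem}[Directed, Unweighted, Exact]\label{thm:main}
There is a fully dynamic algorithm for unweighted directed graphs that supports edge insertions, edge deletions, and queries for a shortest path between any two vertices. After $O(n^{2.322})$ preprocessing, it achieves either of the following worst-case bounds.
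\begin{enumerate}[label=(\alph*),nosep]
\item Update and query time $n^{17/2-4\sqrt3+o(1)}=O(n^{1.572})$.
\item Update time $n^{5-2\sqrt3+o(1)}=O(n^{1.536})$ and query time $O(n^{1.715})$.
\end{enumerate}
The algorithm is randomized and is correct w.h.p.\ against an adaptive adversary.
\end{theorem}

Table~\ref{tbl} compares these bounds with earlier ones, and Theorem~\ref{thm:tradeoff} gives the general trade-off.

The improvement does not depend on the new matrix multiplication bounds. For any value of $\omega$, our algorithm can be run with update and query time $n^{(\omega+1)/2+o(1)}$. This is $O(n^{1.687})$ for the older bound $\omega<2.372$. In contrast, the update exponent in \cite{AB24} is at least $\max\{1+\mu+a,\ 2-\mu+a,\ 2-a\}\ge 7/4$ for every choice of its parameters $\mu$ and $a$.

The main exact result of \cite{AB24} also allows small integer weights, at the price of a factor $W$. A standard reduction (see \cite{KS23}) gives the following.

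\begin{corollary}[Directed, Small Weights, Exact]\label{cor:weights}
For integer edge weights in $[1,W]$, Theorem~\ref{thm:main} holds with $n$ replaced by $nW$.
\end{corollary}

The update bound of \cite{AB24} is subquadratic only when $W<n^{1/4}$. Throughout that range, $(nW)^{1.572}$ is polynomially smaller than $Wn^{1.75}$.

\paragraph{What we take from earlier work.}
We use the Frobenius form through two results of \cite{KS23} and \cite{BKP26}, quoted as Facts~\ref{fact:ks} and~\ref{fact:bkp}. Lazy maintenance of a polynomial matrix inverse is due to Sankowski \cite{San04,San05}. Hitting sets go back to \cite{UY91}, and their use at many scales to \cite{Zwi02}. Extracting witnesses from weighted matrix products follows \cite{AGMN92,Sei95}. The observation that different pieces of a shortest path have nearly disjoint candidate sets is central to \cite{AB24}. Union bounds over the possible behaviors of an adversary are common in robust streaming \cite{BJWY22}.

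Our contribution is to combine such a union bound with disjointness, which limits the number of pieces an adversary can spoil (Section~\ref{sec:few}), and to repair those pieces without revealing further long-lived randomness.

\paragraph{Other Related Work and Open Problems.}
Paths for reachability against adaptive adversaries were studied in \cite{KMS22}, and exact shortest path trees in \cite{BK23}. We do not improve the approximate or deterministic results of \cite{AB24}. That paper asks whether paths can be maintained as fast as distances. Theorem~\ref{thm:main}(b) achieves this for the update time. For both operations together, a gap of about $n^{0.036}$ remains.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and defines the oracles we use. Section~\ref{sec:outline} explains the ideas. Section~\ref{sec:paths} reduces path reporting to the oracles. Section~\ref{sec:apply} implements the oracles and proves Theorem~\ref{thm:main}.

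\subsection{Preliminaries}\label{sec:prelim}

The adversary sees every returned path, but not the memory or the coins of the algorithm. It performs polynomially many operations. ``W.h.p.'' means with probability at least $1-n^{-c}$ for any desired constant $c$. The notation $\tO$ hides polylogarithmic factors, and $\hO$ hides $n^{o(1)}$ factors.

We write $\MM(n^a,n^b,n^c)=n^{\omega(a,b,c)}$, where $\omega(a,b,c)$ is the exponent of rectangular matrix multiplication. It is symmetric in its arguments.

\begin{fact}[{\cite[Theorem 1.2]{ABZ26}, following \cite{Ope26,Uzn26}}]\label{fact:mm}
Over every field and for $a\ge b\ge c\ge0$, we have $\omega(a,b,c)=a+b$ if $c(a+b)\le ab$, and $\omega(a,b,c)\le (ab+bc+ca)^2/(4abc)$ otherwise. In particular, $\omega(1,\frac12,1)=2$, and $\omega(1,b,b)\le 1+b+b^2/4$ for $0\le b\le 1$.
\end{fact}

\paragraph{Fixed endpoints.}
We add two vertices $s,t$ to the graph. To answer a query $(u,v)$, we insert the edges $(s,u)$ and $(v,t)$, find a shortest $st$-path, and delete both edges. So it suffices to report $st$-paths, and each query counts as four updates. We pad $n$ to a power of two.

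\paragraph{Intervals and chains.}
Let $d(u,v)$ be the distance in the current graph $G$. If $d(u,v)<\infty$, define the closed and open \emph{intervals}
\[
I[u,v]=\{w: d(u,w)+d(w,v)=d(u,v)\},\qquad I(u,v)=I[u,v]\setminus\{u,v\}.
\]
Then $|I(u,v)|\ge d(u,v)-1$. The \emph{label} of $v$ is $\ell(v)=d(s,v)$.

Suppose $d(s,t)<\infty$. For $u,v\in I[s,t]$, write $u\preceq v$ if $\ell(u)+d(u,v)\le\ell(v)$; equality then holds. This is a partial order, and for $u\preceq v$ the interval $I[u,v]$ consists of the $w\in I[s,t]$ with $u\preceq w\preceq v$.

A \emph{chain} is a sequence $s=c_0\prec c_1\prec\dots\prec c_m=t$. Its \emph{gaps} are the pairs $(c_{i-1},c_i)$. Joining shortest paths for all gaps gives a shortest $st$-path. The open intervals of different gaps are disjoint, because their ranges of labels are disjoint.

A set $Y$ with $\{u,v\}\subseteq Y\subseteq I[u,v]$ is a \emph{$g$-net} of the gap $(u,v)$ if every $w\in I[u,v]$ has $a,b\in Y$ with $a\preceq w\preceq b$, $d(a,w)\le g$ and $d(w,b)\le g$. Nets are always stored with their labels.

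\paragraph{Oracles.}
In the following definition, $f$ is a global parameter.

\begin{definition}\label{def:oracle}
Let $h,k\ge1$ and $J\subseteq T\subseteq V$. An \emph{$(h,T,J,k)$-oracle} offers the following when $d(s,t)<\infty$.
\begin{itemize}
\item \emph{Forward testers.} A tester holds a set $X\subseteq T\cap I[s,t]$, initially empty. Vertices are inserted with their labels, in nondecreasing order of label, in $\tO(fh)$ time each.

For $w\in T$ and $0\le y\le d(s,t)$, the call $\textsc{Test}(w,y)$ takes $\tO(fh+|X|)$ time. It returns false if no $a\in X$ satisfies $d(a,w)\le y-\ell(a)$. It returns true if some $a\in X$ satisfies $d(a,w)\le\min\{2h,\,y-\ell(a)\}$. Otherwise the answer is some fixed function of $G,X,w,y$.
\item \emph{Backward testers.} These are the same, except that labels are inserted in nonincreasing order, $d(w,a)$ replaces $d(a,w)$, and $\ell(a)-y$ replaces $y-\ell(a)$.
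\item $\textsc{Recover}(u,v,Y)$. Given a $2h$-net $Y\subseteq T$ of a gap $(u,v)$, it returns $I[u,v]\cap J$ if this set has at most $k$ elements, and ``overflow'' otherwise. It takes $\tO(k|Y|fh+k|Y|^2+k^3)$ time.
\end{itemize}
\end{definition}

\section{Technical Outline}\label{sec:outline}

\subsection{Warm-up: An Oblivious Adversary}

Let $\mA$ be the adjacency matrix with random weights, and let $\mB=\sum_i x^i\mA^i$. For a diagonal matrix $\mZ$, the coefficient of $x^{d(u,v)}$ in $(\mB\mZ\mB)[u,v]$ equals $\sum_w \mZ[w,w]\mu_w$ for a vector $\mu$ with support $I[u,v]$. So $\mB\mZ\mB$ provides a linear measurement of an interval. If the interval has few vertices in the support of $\mZ$, a few measurements identify them all.

Take nested random samples $L_h$ of density about $1/h$, for $h=1,2,4,\dots$. Suppose we have a chain through $L_{2h}$ whose open intervals avoid $L_{2h}$. Each of these intervals has $\tO(h)$ vertices, and hence $\tO(1)$ vertices in $L_h$. We recover those vertices and add some of them to the chain, until the open intervals avoid $L_h$. When $h$ reaches $1$, the chain is a path.

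At scale $h$ we need $\tO(n/h)$ rows and columns of $\mB\mZ\mB$, each modulo $x^{O(h)}$. This takes $\tO(n^2)$ space at every scale. If we rebuild this data every $f$ updates, a measurement costs $\tO(fh)$. There are $\tO(n/h)$ gaps, so each scale costs $\tO(nf)$.

\subsection{An Adaptive Adversary}

The returned path reveals $L_h$, so the adversary can create large intervals that avoid it. Replacing $L_h$ is expensive, and we do so only every $F$ updates. However, only $n^{O(F)}$ graphs can be reached in that time. Disjoint intervals avoid $L_h$ independently of one another. A union bound therefore shows that, in \emph{every} reachable graph, only $O(F)$ gaps of a chain can be bad.

To process the bad gaps we use a second family of samples $H_h$. We keep track of all vertices of $H_h$ in the intervals, but never choose a chain vertex because it lies in $H_h$. The output does not depend on $H_h$, so this sample continues to hit every large interval. The bad gaps contain $\tO(F)$ sampled vertices in total. Starting from them, a binary search over labels places each of the $\tO(n/h)$ candidates of the next scale. The total cost is $\tO(nf+nF/h)$.

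At $h=1$, the costs $nF$ for repair and $n^\omega/F$ for resampling balance at $n^{(\omega+1)/2}$. Both costs decrease with $h$, so we stop the process at a scale $K=n^{0.07\ldots}$. Below $K$ we can afford data for all pairs of vertices. This lets us split the remaining large intervals with a sample drawn at query time. We then list each interval of fewer than $K$ vertices completely, using only the hidden samples.

\section{Path Reporting from Oracles}\label{sec:paths}

Fix powers of two $K,f,F$ with
\begin{equation}\label{eq:params}
K\le f,\qquad Kf\le n,\qquad f\ge 8,\qquad 4f\le F\le n.
\end{equation}
Scales $h$ are always powers of two. This section proves the following reduction, whose terms are defined in Section~\ref{sec:samples}.

\begin{theorem}\label{thm:reduction}
Suppose the samples are good for $G$. Suppose we have the upper and lower oracles, and know all distances of at most $n/f$ between vertices of $S_{n/f}$. Then in $\tO(nfK+nF/K)$ time we can compute the reference path or find that $d(s,t)=\infty$.
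\end{theorem}

Section~\ref{sec:few} bounds the number of difficult gaps. Section~\ref{sec:refine} gives three subroutines, and Section~\ref{sec:reduction} combines them.

\subsection{Samples and the Reference Path}\label{sec:samples}

Let $\lambda=C\lceil\log n\rceil$ for a sufficiently large constant $C$, and let $p_h=\min\{1,\lambda/h\}$. Each vertex draws two independent uniform numbers from $[0,1)$. It belongs to $H_h$ if the first is below $p_h$, and to $L_h$ if the second is. Both families grow as $h$ decreases. Put
\[
S_h=H_h\cup L_h\cup\{s,t\}.
\]
Each query also draws a new set $\Phi$, which contains each vertex independently with probability $p_K$. We use these oracles:
\begin{itemize}[nosep]
\item for $K\le h\le n/f$, the \emph{upper} oracle with parameters $(h,\ S_h,\ S_h,\ 10\lambda+2)$;
\item for $1\le h\le K$, the \emph{lower} oracle with parameters $(h,\ V,\ H_h,\ 3\lambda K/h+2)$.
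\end{itemize}

To \emph{saturate} a gap $(u,v)$ with a set $L$, start with $c=u$. While $I(c,v)\cap L$ is nonempty, add its element of smallest label to the chain and make it the new $c$. Ties are broken by vertex index. The open intervals of the resulting gaps avoid $L$.

\begin{definition}\label{def:reference}
The \emph{reference path} is obtained from the chain $(s,t)$ as follows.
\begin{enumerate}[nosep]
\item For $h=n/f,\ n/(2f),\dots,K$, saturate every gap with $L_h$.
\item Saturate every gap $(u,v)$ that has $|I(u,v)|\ge K$ with $\Phi$.
\item Fill each gap with its lexicographically first shortest path.
\end{enumerate}
\end{definition}

The reference path is always a shortest $st$-path. It depends only on $G$, the sets $L_h$, and $\Phi$.

\begin{definition}\label{def:good}
The samples are \emph{good} for $G$ if $|S_h|=\tO(n/h)$ and $|\Phi|=\tO(n/K)$, and if the following holds for every $h\le n/f$, every $r\ge1$, and every union $U$ of $r$ open intervals of $G$. With $\Delta=(r+F)\lambda/4$,
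\begin{align}
\tfrac12p_h|U|-r\lambda/4\ \le\ |H_h\cap U|\ &\le\ 2p_h|U|+r\lambda/4,\label{eq:H}\\
\tfrac12p_K|U|-r\lambda/4\ \le\ |\Phi\cap U|\ &\le\ 2p_K|U|+r\lambda/4,\label{eq:Phi}\\
\tfrac12p_h|U|-\Delta\ \le\ |L_h\cap U|,\qquad |(H_h\cup L_h)\cap U|\ &\le\ 4p_h|U|+\Delta.\label{eq:L}
\end{align}
\end{definition}

For the rest of this section, except in Lemma~\ref{lem:union}, we assume that the samples are good.

\begin{lemma}\label{lem:hit}
An open interval with at least $h$ vertices meets $H_h$, and one with at least $K$ vertices meets $\Phi$. If $0<d(u,v)<\infty$, then there are
\[
a\in\{u\}\cup(H_h\cap I(u,v))\quad\text{and}\quad b\in\{v\}\cup(H_h\cap I(u,v))
\]
with $d(a,v)\le h$ and $d(u,b)\le h$. Consequently, for a gap $(u,v)$, any subset of $I[u,v]$ that contains $u$, $v$ and $H_h\cap I(u,v)$ is an $h$-net.
\end{lemma}

\begin{proof}
The first claim is trivial if the sampling probability is $1$. Otherwise, \eqref{eq:H} or \eqref{eq:Phi} with $r=1$ gives at least $\lambda/2-\lambda/4>0$ sampled vertices.

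Choose $a\in\{u\}\cup(H_h\cap I(u,v))$ closest to $v$. Then $I(a,v)$ avoids $H_h$, so $d(a,v)\le|I(a,v)|+1\le h$. The choice of $b$ is symmetric. For the last claim, apply this to $(u,w)$ and $(w,v)$ for each $w\in I(u,v)$.
\end{proof}

\subsection{Few Gaps Are Difficult}\label{sec:few}

The next lemma will give \eqref{eq:L} even when the adversary knows $L_h$.

\begin{lemma}\label{lem:union}
Fix a graph $G_0$ and an integer $F'\ge0$. Let $X$ contain each vertex independently with probability $p$. W.h.p., for every graph within $2F'$ updates of $G_0$, every $r\ge1$, and every union $U$ of $r$ open intervals of that graph,
\[
\tfrac12p|U|-(r+F')\lambda/4\ \le\ |X\cap U|\ \le\ 2p|U|+(r+F')\lambda/4.
\]
\end{lemma}

\begin{proof}
For a fixed set $U$, the variable $\xi=|X\cap U|$ satisfies
\[
\mathbb E[e^{-\xi}]\le e^{-(1-1/e)p|U|}\le e^{-p|U|/2},\qquad
\mathbb E[e^{\xi}]\le e^{(e-1)p|U|}\le e^{2p|U|}.
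\]
By Markov's inequality, each of the two bounds fails with probability at most $e^{-(r+F')\lambda/4}$. There are at most $n^{4F'}$ graphs, and at most $n^{2r}$ choices of $r$ intervals in each. The total failure probability is at most $\sum_{r\ge1}2n^{4F'+2r}e^{-(r+F')\lambda/4}$, which is at most $n^{-c}$ for large $C$.
\end{proof}

\begin{lemma}\label{lem:heavy}
Consider a chain whose open intervals avoid $L_{2h}$. Call a gap $(u,v)$ \emph{heavy} if $|I(u,v)\cap S_h|>10\lambda$. There are at most $F$ heavy gaps, and their open intervals contain at most $10F\lambda$ vertices of $S_h$ in total.
\end{lemma}

\begin{proof}
Let $U$ be the union of the open intervals of the $r\ge1$ heavy gaps. It contains neither $s$ nor $t$. Since $U$ avoids $L_{2h}$, inequality \eqref{eq:L} gives $p_{2h}|U|\le2\Delta$. We use $p_h\le2p_{2h}$, then \eqref{eq:L} at scale $h$, and the disjointness of the intervals:
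\[
10\lambda r<|S_h\cap U|\le 8p_{2h}|U|+\Delta\le17\Delta\le5(r+F)\lambda.
\]
Hence $r<F$ and $|S_h\cap U|\le10F\lambda$.
\end{proof}

\begin{lemma}\label{lem:large}
Consider a chain whose open intervals avoid $L_K$. Call a gap $(u,v)$ \emph{large} if $|I(u,v)|\ge K$. There are at most $F$ large gaps, and their open intervals contain $O(F\lambda)$ vertices of $S_K\cup\Phi$ in total.
\end{lemma}

\begin{proof}
If $p_K=1$, there are no large gaps. Otherwise let $U$ be the union of the open intervals of the $r\ge1$ large gaps. Disjointness and \eqref{eq:L} give
\[
r\lambda\le p_K|U|\le2\Delta=(r+F)\lambda/2.
\]
So $r\le F$ and $p_K|U|\le F\lambda$. The upper bounds in \eqref{eq:Phi} and \eqref{eq:L} finish the proof.
\end{proof}

\subsection{Refining Gaps}\label{sec:refine}

The first subroutine assigns candidate vertices to gaps. It treats many gaps together, so that no candidate has to be tested against each gap separately.

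\begin{lemma}[Locating vertices]\label{lem:locate}
Suppose we have an $(h,T,J,k)$-oracle, some gaps of a chain, and a $2h$-net in $T$ for each of these gaps. Let $N$ be the total size of the nets, and let $\Gamma\subseteq T$. In time $\tO((N+|\Gamma|)fh+N|\Gamma|)$ we can compute $I(u,v)\cap\Gamma$, with labels, for all of the given gaps $(u,v)$.
\end{lemma}

\begin{proof}
Build one forward tester on the union of the nets. Also build a forward and a backward tester on each individual net. For each $w\in\Gamma$, do the following.
\begin{enumerate}[nosep]
\item Using the first tester, run a binary search for the least $y$ with $\textsc{Test}(w,y)$ true.
\item Find the given gap $(u,v)$ with $\ell(u)<y<\ell(v)$. Discard $w$ if there is none.
\item Accept $w$, with label $y$, if both testers of this gap return true on $(w,y)$.
\end{enumerate}

Suppose $w$ lies in the open interval of a given gap. If $y<\ell(w)$, the test in step 1 is false, because $\ell(w)\le\ell(a)+d(a,w)$ for all $a$. If $y\ge\ell(w)$, it is true by the net property. So the search returns $\ell(w)$. The net property also makes both tests in step 3 succeed.

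Conversely, suppose $w$ is accepted. There are $a,b\in I[u,v]$ with $d(a,w)\le y-\ell(a)$ and $d(w,b)\le\ell(b)-y$. Hence $d(u,w)\le y-\ell(u)$ and $d(w,v)\le\ell(v)-y$. The right sides add up to $d(u,v)$, so both are equalities. Thus $w\in I(u,v)$ and $\ell(w)=y$.

We perform $O(N)$ insertions and $O(|\Gamma|\log n)$ tests, which gives the time bound.
\end{proof}

\begin{lemma}[Saturating a gap]\label{lem:saturate}
Suppose we have an $(h,T,J,k)$-oracle, a gap $(u,v)$, and a set $L$. Let $Y\subseteq T\cap I[u,v]$ be given with labels, and let it contain $u$, $v$ and $(H_h\cup L)\cap I(u,v)$. In time $\tO(|Y|fh+|Y|^2)$ we can saturate the gap with $L$ and compute $Y\cap I[c,c']$ for every new gap $(c,c')$.
\end{lemma}

\begin{proof}
Start with $c=u$ and a forward tester holding $X=\{u\}$. Process $Y\setminus\{u,v\}$ in order of label, breaking ties by index. For each $w$, call $\textsc{Test}(w,\ell(w))$.
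\begin{itemize}[nosep]
\item If the answer is false, skip $w$.
\item If it is true and $w\notin L$, insert $w$ into $X$.
\item If it is true and $w\in L$, add $w$ to the chain, set $c=w$, and start a new tester with $X=\{w\}$.
\end{itemize}

We show by induction that the test is true exactly when $c\prec w$. A true answer gives some $a\in X$ with $c\preceq a\prec w$. Conversely, let $c\prec w$. Lemma~\ref{lem:hit} gives $a\in\{c\}\cup(H_h\cap I(c,w))$ with $d(a,w)\le h$. If $a\ne c$, then $a\in Y$ and $\ell(c)<\ell(a)<\ell(w)$, so $a$ was processed between $c$ and $w$ and was inserted. In both cases $a\in X$, and the test is true.

It follows that the next vertex added to the chain is the first element of $I(c,v)\cap L$, as saturation requires.

Now let $(c,c')$ be a new gap, and let $X$ be the final set of the tester started at $c$. It contains every $w\in Y$ with $c\preceq w$ and $\ell(w)<\ell(c')$. Start a backward tester with $c'$. Process $X$ in order of decreasing label, and insert $w$ when $\textsc{Test}(w,\ell(w))$ is true. The same induction shows that the inserted vertices are those with $w\prec c'$; the vertex supplied by Lemma~\ref{lem:hit} is either $c'$ or a member of $X$ with a larger label than $w$. The backward tester therefore ends with $Y\cap I[c,c']$.

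Each vertex is inserted and tested $O(1)$ times.
\end{proof}

\begin{lemma}[Listing a small interval]\label{lem:small}
Given a gap $(u,v)$ and the labels of $u$ and $v$, the lower oracles let us decide in $\tO(K^2f)$ time whether $|I(u,v)|<K$. If so, we obtain the lexicographically first shortest $uv$-path within the same time.
\end{lemma}

\begin{proof}
If $\ell(v)-\ell(u)>K$, then $|I(u,v)|\ge K$. Otherwise $Y=\{u,v\}$ is a $2K$-net. For $h=K,K/2,\dots,1$, call $\textsc{Recover}(u,v,Y)$ on the lower oracle of scale $h$. Label the returned vertices by Lemma~\ref{lem:locate}, and replace $Y$ by $\{u,v\}\cup(H_h\cap I(u,v))$. This is an $h$-net by Lemma~\ref{lem:hit}, as the next round requires.

If $|I(u,v)|<K$, then \eqref{eq:H} gives $|H_h\cap I(u,v)|\le3\lambda K/h$. So an overflow proves $|I(u,v)|\ge K$, and we stop. If no round overflows, we end with $Y=I[u,v]$, since $H_1=V$. We then know the size of the interval.

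If it is below $K$, walk from $u$, always moving to the out-neighbor of least index in $I[u,v]$ whose label is one larger. This takes $O(K^2)$ time.

In round $h$, both $|Y|$ and $k$ are $\tO(K/h)$. The round costs $\tO(K^2f/h+K^3/h^3)$, which is $\tO(K^2f)$ because $K\le f$.
\end{proof}

\subsection{The Reduction}\label{sec:reduction}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
We follow Definition~\ref{def:reference}. After the round for $h$ in its first step, we maintain this invariant: we know the chain, and for each gap $(u,v)$ we know $Y_{uv}=I[u,v]\cap S_h$ with labels. The chain lies in $L_h\cup\{s,t\}$. So it has $\tO(n/h)$ gaps, each $Y_{uv}$ is an $h$-net, and these nets have total size $\tO(n/h)$.

\emph{The first round.} Let $h=n/f$. Form a graph on $S_h$ with an edge of length $d(a,b)$ whenever $d(a,b)\le h$. By Lemma~\ref{lem:hit} and induction on the distance, it preserves all distances between vertices of $S_h$. Run Dijkstra's algorithm from $s$ and towards $t$. This yields $d(s,t)$ and, if that is finite, the set $I[s,t]\cap S_h$ with labels. Apply Lemma~\ref{lem:saturate} with $L=L_h$. Since $|S_h|=\tO(f)$, the cost is $\tO(nf)$.

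\emph{From $2h$ to $h$.} We use the upper oracle of scale $h$. The current nets lie in $S_{2h}\subseteq S_h$. A gap with $|Y_{uv}|>10\lambda+2$ is heavy. For each other gap call $\textsc{Recover}(u,v,Y_{uv})$, which overflows exactly when the gap is heavy.

For a gap that is not heavy, we label the recovered vertices by Lemma~\ref{lem:locate}. Recovering and labeling take $\tO(fh)$ time per gap, and $\tO(nf)$ in total.

For the heavy gaps, we apply Lemma~\ref{lem:locate} once, to all of them, with $\Gamma=S_h$. Their nets have total size $\tO(\min\{F,n/h\})$ by Lemma~\ref{lem:heavy}. The cost is $\tO(nf+nF/h)$.

We now know $I[u,v]\cap S_h$ for every gap. Applying Lemma~\ref{lem:saturate} to each gap, with $L=L_h$, restores the invariant. The terms $|Y|fh$ sum to $\tO(nf)$. The terms $|Y|^2$ sum to $\tO(n/h)$ over the gaps that are not heavy, and to $\tO(Fn/h)$ over the heavy ones.

\emph{The last two steps.} After the round for $K$, apply Lemma~\ref{lem:small} to every gap. This identifies the large gaps and fills all others.

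For the large gaps we use the lower oracle of scale $K$, which has $T=V$. Apply Lemma~\ref{lem:locate} to all of them with $\Gamma=\Phi$. Then apply Lemma~\ref{lem:saturate} to each, with $L=\Phi$ and $Y=I[u,v]\cap(S_K\cup\Phi)$. By Lemma~\ref{lem:large}, these sets $Y$ have total size $\tO(\min\{F,n/K\})$. Both steps therefore cost $\tO(nf+nF/K)$.

The open intervals of the new gaps avoid $\Phi$, so they have fewer than $K$ vertices by Lemma~\ref{lem:hit}. We fill them by Lemma~\ref{lem:small}. Altogether that lemma is used $\tO(n/K)$ times, at a total cost of $\tO(nfK)$.
\end{proof}

\section{Applying the Reduction}\label{sec:apply}

Section~\ref{sec:tables} maintains the required matrices, and Section~\ref{sec:oracles} builds the oracles from them. In both, the update sequence is treated as independent of the algebraic randomness. Section~\ref{sec:final} justifies this and computes the running times.

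\subsection{Maintaining the Matrices}\label{sec:tables}

Let $\F$ be a field of characteristic two whose size is a sufficiently large polynomial in $n$. Draw a uniform element of $\F$ for each ordered pair of vertices, once and for all. Let $\mA[u,v]$ be this element if $u=v$ or $(u,v)$ is an edge, and $0$ otherwise. An update changes one entry of $\mA$.

A matrix is \emph{generic} if its minimal and characteristic polynomials agree. A \emph{Frobenius form} of a generic $\mA$ consists of matrices $\mathbf U,\mathbf C,\mathbf U^{-1}$ with $\mA=\mathbf U\mathbf C\mathbf U^{-1}$, where $\mathbf C$ is a companion matrix. It can be computed in $\hO(n^\omega)$ time \cite{Sto01}. The next lemma is a variant of one in \cite{KS23}; we prove it in Appendix~\ref{app}.

\begin{lemma}\label{lem:weights}
For a fixed graph, w.h.p.\ $\mA$ is generic, and for all $u,v$ and $0\le i\le n$ we have $\mA^i[u,v]\ne0$ if and only if $d(u,v)\le i$.
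\end{lemma}

\begin{fact}[{\cite[Theorem 1.1]{KS23}}]\label{fact:ks}
A Frobenius form of a generic $\mA$ can be preprocessed in $\tO(n^2)$ time so that, for any $X,Y\subseteq V$ and $h\le n$, the submatrices $\mA^1[X,Y],\dots,\mA^h[X,Y]$ can be computed in $\hO(h\cdot\MM(|X|,n/h,|Y|))$ time.
\end{fact}

\begin{fact}[{\cite[Theorem 1.3]{BKP26}}]\label{fact:bkp}
Suppose we are given a Frobenius form of a generic matrix and $f$ rank-one updates, and the matrix is generic after each of them. A Frobenius form of the final matrix can be computed w.h.p.\ in $\hO(\MM(n,f,f)\,n/f)$ time.
\end{fact}

A \emph{table} is specified by a scale $h\le n/f$, a set $T\subseteq V$, and a diagonal matrix $\mZ$ supported on a set $J\subseteq T$ with $|J|=\tO(n/h)$. Put $\tau=\max\{|T|,n/h\}$. We work in the ring $\mathcal R=\F[x,\epsilon]/(x^{8h},\epsilon^2)$, where an operation takes $\tO(h)$ time. A matrix product over $\mathcal R$ reduces to $O(h)$ products over $\F$ by evaluation and interpolation. Define
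\[
\mB=\sum_i x^i\mA^i,\qquad \mM=(\mI-x\mA-\epsilon\mZ)^{-1}=\mB+\epsilon\,\mB\mZ\mB.
\]
To \emph{maintain the table} is to store a decomposition
\begin{equation}\label{eq:table}
\mM[T,T]=\mM_0[T,T]+\mP\mQ,
\end{equation}
where all three matrices on the right are explicit and $\mP$ has at most $2f$ columns.

\begin{lemma}\label{lem:tables}
Given a Frobenius form of the initial matrix, a collection of tables can be initialized in time $\hO(n^2+\sum h\cdot\MM(\tau,n/h,n))$. It can be maintained in worst-case update time
\[
\hO\Big(\frac{n\,\MM(n,f,f)}{f^2}+\sum\Big(\tau hf+\frac{h\cdot\MM(\tau,f,n)}{f}\Big)\Big).
\]
The sums range over the tables. For each $j$, a Frobenius form of the matrix after $jf$ updates is available by update $(j+1)f$.
\end{lemma}

\begin{proof}
A \emph{checkpoint} for a matrix $\mA_0$ consists of one preprocessed Frobenius form of $\mA_0$ and, for each table, the matrices $\mM_0[T,V]$ and $\mM_0[V,T]$. The subscript $0$ refers to $\mA_0$. For all $X,Y\subseteq V$,
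\begin{equation}\label{eq:fetch}
\mM_0[X,Y]=\mB_0[X,Y]+\epsilon\,\mB_0[X,J]\,\mZ[J,J]\,\mB_0[J,Y].
\end{equation}
To build the first checkpoint, compute $\mB_0[T,V]$ and $\mB_0[V,T]$ by Fact~\ref{fact:ks} and apply \eqref{eq:fetch}. This takes the stated time.

A checkpoint contains $\mB_0[V,J]$ and $\mB_0[J,V]$. So by Fact~\ref{fact:ks} and \eqref{eq:fetch}, we can \emph{fetch} any submatrix $\mM_0[X,Y]$ in time $\hO(h\cdot\MM(|X|,n/h,|Y|))$.

\emph{Up to $2f$ updates after a checkpoint.} Let update $i$ add $\delta_i$ to entry $(u_i,v_i)$, and let $\mM_i$ be the resulting inverse. By the Sherman--Morrison formula, $\mM_i=\mM_{i-1}+P_iQ_i$ for the column $P_i$ and row $Q_i$ given by
\begin{align*}
P_i(w)&=\theta_i\Big(\mM_0[w,u_i]+\sum_{j<i}P_j(w)Q_j(u_i)\Big),
&\theta_i&=\frac{x\delta_i}{1-x\delta_i\mM_{i-1}[v_i,u_i]},\\
Q_i(w)&=\mM_0[v_i,w]+\sum_{j<i}P_j(v_i)Q_j(w).
\end{align*}
The denominator has constant term $1$, so it is a unit. Let $D$ be the set of endpoints of these updates. We store all $\theta_j$, and all $P_j(w)$ and $Q_j(w)$ for $w\in T\cup D$. This gives \eqref{eq:table}.

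When a vertex $w$ joins $D$, we fetch $\mM_0[w,D]$ and $\mM_0[D,w]$ in $\hO(nf)$ time. We evaluate its earlier entries $P_j(w),Q_j(w)$ in order of $j$, with $O(f^2)$ ring operations. Computing $\theta_i$ and the vectors $P_i,Q_i$ on $T\cup D$ then takes $O((|T|+f)f)$ ring operations. Since $f\le n/h\le\tau$, the total is $\hO(\tau hf)$.

\emph{The next checkpoint.} Let $D$ now contain the endpoints of the first $f$ updates, and let $\mE$ be the total change to $\mA[D,D]$. The Woodbury identity gives
\[
\mM_f=\mM_0+\mM_0[V,D]\,\big(\mI-x\mE\,\mM_0[D,D]\big)^{-1}\,x\mE\,\mM_0[D,V].
\]
We fetch $\mM_0[V,D]$ and $\mM_0[D,V]$. The inverse in the middle takes $O(\log n)$ products, since $x^{8h}=0$. Thus $\mM_f[T,V]$ and $\mM_f[V,T]$ cost $\hO(h\cdot\MM(\tau,f,n))$. Facts~\ref{fact:bkp} and~\ref{fact:ks} give the new preprocessed Frobenius form. The old checkpoint is left intact.

\emph{Worst-case time.} Checkpoint $j$ describes the matrix after $jf$ updates. For $j\ge1$, during updates $jf+1,\dots,(j+1)f$, we use the representation based on checkpoint $j-1$. It has seen at most $2f$ updates. In the first half of this period we compute checkpoint $j$, spreading the work evenly. In the second half we feed the updates after number $jf$ to a representation based on checkpoint $j$, two at a time. It catches up at the end of the period, and we switch to it.
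\end{proof}

\subsection{Oracles}\label{sec:oracles}

\begin{lemma}\label{lem:oracle}
Let $h\le n/f$ and $|J|=\tO(n/h)$. An $(h,T,J,k)$-oracle that is correct w.h.p.\ can be obtained from $2k+1$ tables with scale $h$ and set $T$.
\end{lemma}

\begin{proof}
Assign distinct nonzero elements $\gamma_w\in\F$ and independent uniform elements $z_w\in\F$ to the vertices $w\in J$. The tables use the diagonal matrices with entries $\gamma_w^i$ on $J$, for $0\le i<2k$, and the one with entries $z_w$.

Put $g=2h$. \emph{Block} $q$ consists of the labels in $[qg,(q+1)g)$. Each tester and each call to \textsc{Recover} draws new uniform coefficients $\rho_a,\rho'_a\in\F$ for its vertices $a$. We write $[x^i]$ for coefficient extraction, which gives zero for $i<0$.

\emph{Testers.} Setting $\epsilon=0$ in any table gives $\mB[T,T]=\mB_0[T,T]+\mP\mQ$. Let $y$ lie in block $q$. For $a\in X$, put $e(a)=g$ if $\ell(a)$ lies in a block before $q-1$, and $e(a)=y-\ell(a)$ otherwise. In both cases
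\[
\min\{g,\,y-\ell(a)\}\le e(a)\le y-\ell(a)\qquad\text{and}\qquad e(a)<2g.
\]
The call $\textsc{Test}(w,y)$ returns whether
\begin{equation}\label{eq:test}
\sum_{a\in X}\rho_a\,[x^{e(a)}]\,\mB[a,w]\ne0.
\end{equation}
By Lemma~\ref{lem:weights}, w.h.p.\ this holds exactly when some $a\in X$ has $d(a,w)\le e(a)$. That meets Definition~\ref{def:oracle}.

The contribution of $\mB_0$ to \eqref{eq:test} takes $|X|$ lookups. For the contribution of $\mP\mQ$, let $X_j$ be the vertices of $X$ with labels in block $j$. For each nonempty block we store the row vectors
\[
\sigma_j=\sum_{a\in X_j}\rho_a\,x^{\ell(a)-jg}\,\mP[a,\cdot],\qquad
\pi_j=\sum_{i\le j}\ \sum_{a\in X_i}\rho_a\,\mP[a,\cdot].
\]
Labels arrive in nondecreasing order, so an insertion changes or creates only the last pair of vectors. It costs $\tO(fh)$. The contribution of $\mP\mQ$ is
\[
[x^g]\big(\pi_{q-2}\,\mQ[\cdot,w]\big)+\sum_{j\in\{q-1,q\}}[x^{y-jg}]\big(\sigma_j\,\mQ[\cdot,w]\big).
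\]
Here $\sigma_j=0$ for an empty block, and $\pi_{q-2}$ is read from the last nonempty block up to $q-2$, or is zero if there is none. This also costs $\tO(fh)$. Backward testers are obtained by transposing all matrices and using the labels $d(s,t)-\ell(a)$.

\emph{Recover.} Let $Y_j$ be the vertices of $Y$ with labels in block $j$. Let $\Pi$ be the union of the sets $Y_j\times Y_{j'}$ with $j\le j'\le j+2$. For each table we compute
\begin{equation}\label{eq:measure}
\sum_{(a,b)\in\Pi}\rho_a\rho'_b\,[x^{\ell(b)-\ell(a)}]\,(\mB\mZ\mB)[a,b]\ =\ \sum_{w\in J}\mZ[w,w]\,\mu_w,
\end{equation}
where
\[
\mu_w=\sum_{(a,b)\in\Pi}\rho_a\rho'_b\sum_{i+i'=\ell(b)-\ell(a)}\mA^i[a,w]\,\mA^{i'}[w,b].
\]

A nonzero term of the inner sum implies $d(a,w)+d(w,b)\le\ell(b)-\ell(a)\le d(a,b)$. This forces $a\preceq w\preceq b$ and $i=d(a,w)$. Conversely, if $a\preceq w\preceq b$, then that one term is nonzero by Lemma~\ref{lem:weights}. So $\mu_w=0$ for $w\notin I[u,v]$.

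For $w\in I[u,v]$, the net property supplies $a\preceq w\preceq b$ with $\ell(b)-\ell(a)\le2g$, so $(a,b)\in\Pi$. Then $\mu_w$ is a nonzero bilinear form in $\rho,\rho'$. Hence w.h.p.\ the vector $\mu=(\mu_w)_{w\in J}$ has support exactly $I[u,v]\cap J$.

To evaluate \eqref{eq:measure}, take the coefficient of $\epsilon$ in \eqref{eq:table}. The part from $\mM_0$ takes at most $|Y|^2$ lookups. For the rest, form
\[
\sigma_j=\sum_{a\in Y_j}\rho_a\,x^{\ell(a)-jg}\,\mP[a,\cdot],\qquad
\sigma'_j=\sum_{b\in Y_j}\rho'_b\,x^{(j+1)g-\ell(b)}\,\mQ[\cdot,b]
\]
for the nonempty blocks. The pairs in $Y_j\times Y_{j'}$ contribute the coefficient of $\epsilon\,x^{(j'-j+1)g}$ in $\sigma_j\sigma'_{j'}$. This exponent is at most $6h$, so it is within our precision. Each table thus costs $\tO(|Y|fh+|Y|^2)$.

The first $2k$ values are the power sums $\sum_w\mu_w\gamma_w^i$. Reed--Solomon syndrome decoding \cite{Ber68,Ber70} finds in $\tO(k^3)$ time the unique vector $\mu'$ with at most $k$ nonzero entries and these power sums, if one exists. We return the support of $\mu'$ if $\sum_wz_w\mu'_w$ equals the last value. In all other cases we report overflow.

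If $\mu$ has at most $k$ nonzero entries, then $\mu'=\mu$. Otherwise $\mu'\ne\mu$. Neither vector depends on $z$, so the check then passes with probability $1/|\F|$.
\end{proof}

\subsection{Final Complexities}\label{sec:final}

\begin{theorem}\label{thm:tradeoff}
Let $K,f,F$ be powers of two satisfying \eqref{eq:params}. Exact shortest paths in a fully dynamic unweighted digraph can be reported, w.h.p.\ and against an adaptive adversary, with preprocessing time $\hO(Kn^\omega)$, worst-case update time $\hO(\mathcal U)$, and worst-case query time $\hO(\mathcal U+nF/K)$. Here
\[
\mathcal U=nfK+\frac{K\cdot\MM(n,f,n)}{f}+\frac{n\cdot\MM(n,f,f)}{f^2}+\max_{K\le h\le n/f}\frac{h\cdot\MM(n/h,n/h,n)}{F}.
\]
\end{theorem}

\begin{proof}
\emph{Lower oracles.} The sets $H_h$ are drawn once. We maintain the tables of all lower oracles permanently, as one collection. Scale $h$ has $\tO(K/h)$ tables with $\tau=n$. By Lemma~\ref{lem:tables}, their initialization costs $\hO(Kn^\omega)$. Their update time is bounded by the first three terms of $\mathcal U$.

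\emph{Upper oracles.} For fixed sets $L_h$, each scale has $\tO(1)$ tables with $\tau=\tO(n/h)$. Splitting one dimension into blocks of size $f$ gives
\[
h\cdot\MM(n/h,f,n)\le(n/f)\cdot\MM(f,f,n).
\]
So this collection has update time $\hO(nf+n\,\MM(n,f,f)/f^2)$. Given a Frobenius form, it is initialized in time $\hO(\max_h h\cdot\MM(n/h,n/h,n))$.

In one table of scale $h=n/f$ we also keep the sum \eqref{eq:table} explicitly. Each update adds one outer product, at cost $\tO(|S_h|^2h)=\tO(nf)$. By Lemma~\ref{lem:weights}, this matrix gives the bounded distances that Theorem~\ref{thm:reduction} needs.

\emph{Resampling.} Let $G_j$ be the graph after $j$ updates. For each $i\ge0$ we draw a new family $L^{(i)}$ and build a collection of upper tables for it, starting from $G_{iF}$. Collection $0$ is built during preprocessing and is used until update $2F$.

For $i\ge1$, the permanent collection supplies a Frobenius form for $G_{iF}$ by update $iF+f$. We spread the initialization of collection $i$ over the updates from then until $iF+F/2$. There are at least $F/4$ of them, and this accounts for the last term of $\mathcal U$. We then feed it two updates at a time, so it catches up at update $(i+1)F$. It answers queries until update $(i+2)F$ and is then discarded. At most two upper collections exist at once.

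A query consists of four updates and one call to Theorem~\ref{thm:reduction}. An operation that exceeds its time bound is aborted; we show next that w.h.p.\ this never happens.

\emph{Adaptivity.} Consider an ideal interaction in which the adversary always receives the reference path for the current family $L^{(i)}$ and the current $\Phi$. The graphs in this interaction depend only on the adversary's coins, the families $L^{(i)}$, and the sets $\Phi$. They are independent of all remaining randomness: the sets $H_h$, the entries of $\mA$, the values $z_w,\rho_a,\rho'_a$, and the coins used for Frobenius forms. Run our algorithm alongside this interaction. W.h.p.\ all of the following hold.
\begin{enumerate}
\item Lemma~\ref{lem:weights} holds for every $G_j$, and every Frobenius form is computed correctly.
\item The samples have the sizes in Definition~\ref{def:good}, by the Chernoff bound.
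\item Inequalities \eqref{eq:H} and \eqref{eq:Phi} hold at every query. This is Lemma~\ref{lem:union} with $F'=0$, because $H_h$ and the current $\Phi$ are independent of the current graph.
\item Inequalities \eqref{eq:L} hold at every query. Indeed, $L^{(i)}$ affects no output before update $(i+1)F$ when $i\ge1$. So for every $i$, the samples $L^{(i)}_h$ and $H_h\cup L^{(i)}_h$ are independent of $G_{iF}$. Their rates are $p_h$ and at most $2p_h$. They are used only on graphs within $2F$ updates of $G_{iF}$, so Lemma~\ref{lem:union} applies with $F'=F$.
\item Every oracle call is answered correctly. The sequence of calls that results from correct answers is determined by the graphs and the samples. It is independent of $z,\rho,\rho'$, so a union bound over these polynomially many calls applies.
\end{enumerate}
Under these events, Theorem~\ref{thm:reduction} shows that the algorithm computes the reference path at every query, within the time bound. By induction over the operations, the real interaction with the same coins is then identical to the ideal one.
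\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We round all parameters to powers of two and use Fact~\ref{fact:mm}. For $h=n^\beta$, it gives
\[
h\cdot\MM(n/h,n/h,n)\le n^{2+(1-\beta)^2/4},
\]
and the right side decreases with $\beta$.

For (a), let $\eta=7-4\sqrt3<0.0718$, which satisfies $(1-\eta)^2=12\eta$. Choose
\[
K=n^\eta,\qquad f=n^{1/2},\qquad F=n^{1/2+2\eta}.
\]
The four terms of $\mathcal U$ have exponents at most
\[
\tfrac32+\eta,\qquad \tfrac32+\eta,\qquad \tfrac{25}{16},\qquad 2+\tfrac{(1-\eta)^2}{4}-\tfrac12-2\eta=\tfrac32+\eta.
\]
The term $nF/K$ also has exponent $\frac32+\eta$. The maximum is $\frac32+\eta=\frac{17}2-4\sqrt3<1.572$. The preprocessing exponent is $\frac94+\eta<2.322$.

For (b), let $\kappa=4-2\sqrt3<0.536$, which satisfies $2-\kappa+\kappa^2/4=1+\kappa$. Choose $K=1$, $f=n^\kappa$ and $F=n^{5/4-\kappa}$. The terms of $\mathcal U$ have exponents at most
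\[
1+\kappa,\qquad 1+\tfrac1{4\kappa},\qquad 2-\kappa+\tfrac{\kappa^2}4,\qquad 1+\kappa.
\]
Each is at most $1+\kappa=5-2\sqrt3$. The query exponent is $\frac94-\kappa<1.715$.
\end{proof}

The bound $n^{(\omega+1)/2+o(1)}$ from the introduction follows with $K=1$, $f=n^{(\omega-1)/2}$ and $F=4f$. Splitting the products into square blocks bounds each of the last three terms of $\mathcal U$ by $O(n^\omega/f)$.

\begin{proof}[Proof of Corollary~\ref{cor:weights}]
Replace each vertex $v$ by a path $v_W\to\dots\to v_1$. Represent an edge $(u,v)$ of weight $j$ by the edge $(u_1,v_j)$. Paths from $u_1$ to $v_1$ correspond to $uv$-paths of the same length. The new graph has $nW$ vertices, and a weight change becomes at most two updates.
\end{proof}

\appendix
\section{Random Weights}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Regard the weights as variables. The discriminant of the characteristic polynomial of $\mA$ has degree at most $n^2$ in them. It is not the zero polynomial, since it is nonzero at a diagonal matrix with distinct entries. By the Schwartz--Zippel lemma, w.h.p.\ the eigenvalues of $\mA$ are distinct, and then $\mA$ is generic.

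The entry $\mA^i[u,v]$ is the sum of the monomials of all $uv$-walks with $i$ steps, where a step may be a loop. It is zero if $d(u,v)>i$. Otherwise, take $i-d(u,v)$ loops at $u$ and then follow a fixed shortest path. No other $uv$-walk uses the same multiset of steps, so this monomial has coefficient $1$. The entry is therefore a nonzero polynomial of degree at most $n$. The Schwartz--Zippel lemma and a union bound over $u,v,i$ complete the proof.
\end{proof}

\end{document}
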